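\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,tikz}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\cN{\mathcal{N}}
\def\cX{\mathcal{X}}
\def\cY{\mathcal{Y}}
\def\cZ{\mathcal{Z}}
\def\one{\mathbf{1}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title{A planar monotile that simulates any set of Wang tiles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that any set of Wang tiles can be simulated by a single tile of the plane, using its shape alone. The tile is contractible, being made of finitely many polygonal discs joined at points, and it carries no matching rules. It tiles the plane precisely when the Wang tiles do, and tiles periodically precisely when they do. It is therefore undecidable whether a single tile admits a tiling of the plane, and there is an aperiodic monotile none of whose tilings is computable. We also show that the problem remains undecidable for tiles made from a bounded number of unit squares. The case of a tile which is a topological disc is left open.
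\end{abstract}

\maketitle

\section{Introduction}

Rules that only concern neighbouring tiles can have very complicated global consequences. Berger \cite{Ber} proved that no algorithm decides whether a finite set of Wang tiles, squares with prescribed horizontal and vertical adjacencies, can tile the plane. Along the way he found a set which tiles only non-periodically. Much effort has since gone into reproducing these two phenomena with as few tiles as possible.

For non-periodicity the goal was a single tile, and the answer depends on the shapes and rules that one allows. The hexagon of Socolar and Taylor \cite{ST} has rules involving tiles which do not touch. These may be traded for a shape with disconnected interior. Walton and Whittaker \cite{WW} found an aperiodic hexagon whose rules are checked across shared edges, although they cannot be imposed by shape. Smith, Myers, Kaplan and Goodman-Strauss \cite{Hat,Spectre} then found the hat and the spectre, topological discs which need no rules. Each of these tiles forces one particular hierarchical structure.

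Whether one tile can be as complicated as an arbitrary set of Wang tiles is a long-standing question \cite{GS}. Undecidability was proved for five polyominoes by Ollinger \cite{Oll}, for three polygons by Demaine and Langerman \cite{DL3}, for two polygons by Stade \cite{Sta}, and for two polyominoes, one of them disconnected, in \cite{MIT}. Stade also proved it for one polygon \emph{with} edge-to-edge matching rules, and Demaine and Langerman \cite{DL1} recently proved it for one polycube in $\R^3$. In contrast, tiling $\Z^2$ by translates of one finite set is decidable \cite{Bha}. The case of one unmarked planar tile with rotations is listed as open in \cite{MIT} and in \cite[Table 2]{DL1}, even for disconnected polyominoes.

In this paper we settle that case. A \emph{tile} is a finite union of closed polygons. A \emph{tiling} is a covering of the plane by isometric copies of it with disjoint interiors, and is \emph{periodic} if some non-zero translation preserves it. We write $R$ for the anticlockwise quarter-turn about the origin. Our main theorem is the following.

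\begin{thm}\label{thm: main}
There is an algorithm which, given a finite set $\tau$ of Wang tiles, produces a contractible tile $T$ with rational vertices such that:
\begin{enumerate}
\item $T$ admits a tiling if and only if $\tau$ does;
\item $T$ admits a periodic tiling if and only if $\tau$ does;
\item after an isometry, any tiling by $T$ consists of integer translates of $T$, $RT$, $R^2T$ and $R^3T$, and a tiling by $\tau$ can be read from it by a local rule.
\end{enumerate}
\end{thm}

In particular, every aperiodic set of Wang tiles gives an aperiodic monotile, which needs neither matching rules nor reflections. Applying the theorem to the results of Berger \cite{Ber} and Myers \cite{Mye} gives the next statement.

\begin{cor}
It is undecidable whether a contractible tile admits a tiling, whether or not reflections are allowed. There is a contractible tile which admits tilings, but for none of them can an algorithm list the positions of the tiles relative to one fixed tile.
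\end{cor}

The tile $T$ is not a topological disc. Like the connected form of the Socolar--Taylor tile it has cut points, and the number of discs from which it is made grows with $\tau$. If connectedness is given up then the number of pieces can be bounded, and only the distances between them need grow.

\begin{thm}\label{thm: bounded}
There is a constant $c$ for which it is undecidable whether a union of at most $c$ squares of the unit grid admits a tiling, whether or not reflections are allowed.
\end{thm}

The proof of Theorem \ref{thm: main} may be outlined as follows. We build a long thin tile $X$, symmetric under a half-turn, with a binary word written along it. Its copies are forced to lie along rows and columns, crossing at cut points, and the letters must agree at every crossing. This crossword has only one solution, in which the offsets of the rows spell out the word (Section \ref{sec: crossword}). So we can prescribe a complicated periodic set of positions for the horizontal copies of $X$. The tile $T$ is a union of three translates of $X$, and a tiling by $T$ is then a partition of these positions into trominoes (Section \ref{sec: main}). In Section \ref{sec: tromino} we show that such partitions can simulate $\tau$. Theorem \ref{thm: bounded} is proved in Section \ref{sec: bounded}.

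Several ingredients have precedents. It was shown in \cite{MIT} that completing a periodic placement of trominoes is undecidable. We need only two orientations and a special form of period, so we give a different proof, based on a picture resembling the honeycombs of Knutson and Tao \cite{KT}. Perpendicular families of long tiles that read one another occur in Stade's weave pattern \cite{Sta}. Encoding colours by keys goes back to Golomb \cite{Gol}, and Lemma \ref{lem: equations} adapts the method of Greenfeld and Tao \cite{GT} for combining several tiling equations into one.

\section{Trominoes on stripes}\label{sec: tromino}

Let $\delta=\{(0,0),(1,0),(0,1)\}$. A \emph{tromino} is a translate of $\delta$ or of $-\delta$, and a \emph{tromino tiling} of a subset of $\Z^2$ is a partition of it into trominoes. We assume throughout that no tile of $\tau$ may lie directly above itself. This is arranged by recording the parity of the row in each tile, which does not affect Theorem \ref{thm: main}.

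\begin{prop}\label{prop: stripes}
From $\tau$ one can compute an even integer $m>0$, an odd integer $n\ge5$ and a set $E=E+n\subset\Z$ with the following properties, where
\[
\lambda(x,y)=mx+(m+1)y,\qquad C=\lambda^{-1}(E).
\]
\begin{enumerate}
\item $\Z^2\setminus C$ has a doubly periodic tromino tiling.
\item There are local rules taking tromino tilings of $C$ to tilings by $\tau$, and tilings by $\tau$ to tromino tilings of $C$. Under both, translations by the lattice $\Lambda=\lambda^{-1}(n\Z)$ correspond isomorphically to shifts by $2\Z\times\Z$.
\end{enumerate}
\end{prop}

We call $\lambda(z)$ the \emph{level} of $z$.

\subsection{Balanced labellings}
Put $b_1=(1,0)$, $b_2=(0,1)$ and $b_3=(0,0)$. The honeycomb graph $H$ has a \emph{source} $o_a$ and a \emph{sink} $s_a$ for each $a\in\Z^2$, and an edge $(a,k)$ of \emph{direction} $k$ from $o_a$ to $s_{a+b_k}$, for $k=1,2,3$.

Choose distinct powers of four $h_i(t)$, for $i\in\Z/2$ and $t\in\tau$, and let
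\begin{align*}
\cX_i&=\{h_i(t)-h_i(t') : t\text{ may lie above }t'\},\\
\cY_i&=\{h_{i-1}(t')-h_i(t) : t'\text{ may lie to the left of }t\},\\
\cZ_i&=\{h_{i-1}(t')-h_i(t) : t,t'\in\tau\}.
\end{align*}
Each edge $e=(a,k)$ is given a set $V(e)$ of permitted labels:
\[
\begin{array}{c|ccc}
a_1\bmod 3&k=1&k=2&k=3\\ \hline
0&\cX_0&\cY_0&-\cZ_0\\
1&\cX_1&\cY_1&-\cZ_1\\
2&\cX_1&\{0\}&-\cX_1
\end{array}
\]
A labelling $v(e)\in V(e)$ is \emph{balanced} if the three labels at each vertex sum to zero.

\begin{lemma}\label{lem: labellings}
Balanced labellings correspond bijectively to tilings $(t_{i,j})$ by $\tau$, where the edge $((\lfloor 3i/2\rfloor,j),1)$ has label $h_i(t_{i,j})-h_i(t_{i,j-1})$.
\end{lemma}

\begin{proof}
When $a_1\equiv2 \pmod 3$, balance at $o_a$ and $s_a$ says just that $v(a,1)=-v(a,3)=v(a-b_1,1)$. For $a=(\lfloor3i/2\rfloor,j)$, write $x_{i,j}$, $y_{i,j}$ and $-z_{i,j}$ for the labels of $(a,1)$, $(a,2)$ and $(a,3)$. The remaining conditions are
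\begin{equation}\label{eq: balance}
x_{i,j}+y_{i,j}=z_{i,j}=x_{i-1,j}+y_{i,j-1}.
\end{equation}
A tiling gives the solution $x_{i,j}=h_i(t_{i,j})-h_i(t_{i,j-1})$, $y_{i,j}=h_{i-1}(t_{i-1,j})-h_i(t_{i,j})$.

Conversely, write a solution as
\[
x_{i,j}=h_i(t_{i,j})-h_i(p_{i,j}),\quad y_{i,j}=h_{i-1}(l_{i,j})-h_i(r_{i,j}),\quad z_{i,j}=h_{i-1}(l'_{i,j})-h_i(r'_{i,j}).
\]
A sum of three powers of four determines its terms, and $t_{i,j}\ne p_{i,j}$. So the first equation of \eqref{eq: balance} gives $l'_{i,j}=l_{i,j}$, $r_{i,j}=t_{i,j}$ and $r'_{i,j}=p_{i,j}$. The second gives $r'_{i,j}=r_{i,j-1}$ and $l'_{i,j}=t_{i-1,j}$. Hence $p_{i,j}=t_{i,j-1}$ and $l_{i,j}=t_{i-1,j}$, and $(t_{i,j})$ is a tiling by $\tau$.
\end{proof}

\subsection{Nodes, links and splitters}
A \emph{node} is a point of $\cN=\{u\in\Z^3:u_1+u_2+u_3=0\}$. With indices taken modulo $3$, let $d_k=e_{k+1}-e_{k-1}$, so that
\[
d_1=(0,1,-1),\qquad d_2=(-1,0,1),\qquad d_3=(1,-1,0).
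\]
Two nodes are \emph{adjacent} if they differ by some $\pm d_k$. Over each node $u$ we place three \emph{cells} $[u,k]=3u-d_k$, and call $k$ the \emph{type} of the cell.

The vectors $d_1-d_2$ and $d_1-d_3$ generate the lattice $\cN'$ of nodes whose coordinates are congruent modulo $3$. Every point of $-d_1+\cN'$ is a cell in exactly one way. We identify the set of cells with $\Z^2$ by
\[
(x,y)\longleftrightarrow -d_1+x(d_1-d_2)+y(d_1-d_3),
\]
so that $\delta$ becomes $\{-d_1,-d_2,-d_3\}$.

The translates of $\delta$ are the sets $\{c-d_1,c-d_2,c-d_3\}$ with $c=3p-\sigma(1,1,1)$, where $p\in\Z^3$ has coordinate sum $\sigma\in\{0,\pm1\}$. The translates of $-\delta$ are the sets $\{c+d_1,c+d_2,c+d_3\}$ with $c=3u+d_k$. Using $d_k-d_{k+1}=(1,1,1)-3e_{k-1}$, we find that every tromino is one of the following:
\begin{itemize}
\item the \emph{resting tromino} $\{[u,1],[u,2],[u,3]\}$ at a node $u$;
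\item the \emph{splitter} $\{[p-\sigma e_{k-\sigma},k]:k=1,2,3\}$ at a point $p$ of coordinate sum $\sigma=\pm1$;
\item the \emph{link} $\{[u,k-1],[u,k+1],[u+d_k,k]\}$ from $u$ to $u+d_k$.
\end{itemize}
Each has one cell of each type. Give the cell $[u,k]$ the \emph{weight} $u_k$. Then resting trominoes and links have total weight $0$, and a splitter has total weight $\sigma$.

\subsection{Tracks}
Let $\nu\geq1$ bound the cardinalities of the sets $V(e)$ and the absolute values of their elements. Put
\[
Q=24\nu^2+2,\qquad \rho=Q\nu+3,\qquad L=1000\rho+1.
\]
We draw $H$ by setting $s_a=a_1\alpha+a_2\beta$ and $o_a=s_a+(1-L,L,0)$, where
\[
\alpha=(1-L,\,2L-1,\,-L),\qquad \beta=(-2L-1,\,L,\,L+1).
\]
Sinks have coordinate sum $0$ and sources have coordinate sum $1$. The edges of directions $1$, $2$, $3$ are the vectors $Ld_1-e_2$, $(L+1)d_2-e_1$, $Ld_3-e_1$. So $H$ is drawn as a nearly regular hexagonal grid, and the $k$th coordinate is constant on an edge of direction $k$.

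For an edge $e$ of direction $k$ with sink $s$, and for $v\in V(e)$, the \emph{track} of $v$ on $e$ is
\[
\{u\in\cN : u_k=s_k+Qv,\ \ -\rho\le u_{k-1}-s_{k-1}\le L+\rho\}.
\]
It stays within $3\rho$ of $e$ in the maximum norm, and different tracks on $e$ are at least $Q$ apart. As $L$ is much larger than $\rho$, we have:
\begin{itemize}
\item[$(*)$] if nodes on two different tracks are equal or adjacent, then the tracks belong to different edges with a common endpoint, and the nodes are within $L/10$ of it.
\end{itemize}

A node is \emph{active} if it lies on a track. Assign it to the \emph{region} of the sink of that edge if $u_{k-1}-s_{k-1}<L/2$, and to the region of the source otherwise. By $(*)$ this is well defined. Each track has exactly one link running from the region of its source to the region of its sink, which we call its \emph{gate}. Let $C_0$ be the set of cells over active nodes. By $(*)$, the gates are the only trominoes in $C_0$ that meet two regions.

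Let $C$ be $C_0$ with the gates of the edges $(a,2)$, $a_1\equiv 2\pmod 3$, removed. Each of these edges has a single track. We regard tromino tilings of $C$ as tromino tilings of $C_0$ which use these gates.

\begin{lemma}\label{lem: forcing}
A tromino tiling of $C$ uses exactly one gate on each edge. The labels of the corresponding tracks form a balanced labelling.
\end{lemma}

\begin{proof}
A region has equally many cells of each type. A gate of direction $k$ has its cell of type $k$ in the region of the sink, and its other two cells in the region of the source. Counting types shows that the three edges at any vertex carry the same number of used gates. This number is $1$ on some edges, and so on all of them.

Next, a region contains at most $24\nu^2$ splitters. Indeed, the three nodes $p-\sigma e_j$ of a splitter are pairwise adjacent and do not lie on a single track. By $(*)$, two of them lie on tracks of different directions $k$ and $k'$. There are at most $3\nu^2$ such pairs of tracks at a vertex. Each pair leaves two choices for each of $\sigma$, $p_k$ and $p_{k'}$, and these determine $p$.

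Now let $v_1,v_2,v_3$ be the labels selected at a vertex $z$. The cells of its region have total weight $0$. The part of the $k$th used gate in this region has weight $z_k+Qv_k$ if $z$ is a sink, and the negative of this if $z$ is a source. Of the other trominoes only splitters have non-zero weight, so
\[
|z_1+z_2+z_3+Q(v_1+v_2+v_3)|\le24\nu^2.
\]
Since $z_1+z_2+z_3\in\{0,1\}$ and $Q=24\nu^2+2$, it follows that $v_1+v_2+v_3=0$.
\end{proof}

\begin{lemma}\label{lem: wires}
Every balanced labelling arises from a tromino tiling of $C$, given by a local rule, in which all active nodes off the selected tracks carry resting trominoes.
\end{lemma}

\begin{proof}
Move each vertex $z$ to $z'=z+Q(v_1,v_2,v_3)$, where the $v_k$ are the labels at $z$. This preserves its coordinate sum. For an edge of direction $k$ from $o$ to $s$, the nodes $o'-e_{k-1}$ and $s'$ both lie on the selected track. We call the nodes from the first to the second, in steps of $d_k$, a \emph{wire}. It passes through the gate.

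The three wires at a sink meet only in $s'$. At a source, the tracks of directions $k$ and $k+1$ can meet only in $o'-e_{k-1}$, which is one step behind the start $o'-e_k$ of the wire of direction $k+1$. So these wires are disjoint, and by $(*)$ there are no other intersections.

Place the splitter at each $o'$, a link between each pair of consecutive nodes of a wire, and a resting tromino at each active node on no wire. Consider a node on a wire of direction $k$, other than the last. Its cell of type $k$ is covered by the splitter or by the incoming link, and its other cells by the outgoing link. The cells over $s'$ are covered by the three incoming links. This is the required tiling.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: stripes}]
The set $C$ is invariant under the translations $9\alpha$ and $3\beta$ of the cells. Under Lemma \ref{lem: labellings} these correspond to the shifts $(2,0)$ and $(0,1)$ of a tiling by $\tau$.

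Let $m=3L+1$, which is even. The linear form $Lu_1+(2L+1)u_2$ takes the values $m$ on $d_1-d_2$ and $m+1$ on $d_1-d_3$, so on translations of the cells it equals $\lambda$. Its kernel there is generated by $(m+1)(d_1-d_2)-m(d_1-d_3)=-3\beta$. Its value on $9\alpha$ is the odd number $n=9(3L^2+L-1)$. Hence $9\alpha$ and $3\beta$ generate $\Lambda$, and $C=\lambda^{-1}(E)$ for a set $E=E+n$.

The complement of $C$ is tiled by the removed gates and the resting trominoes at inactive nodes, which proves (1). Part (2) follows from Lemmas \ref{lem: labellings}, \ref{lem: forcing} and \ref{lem: wires}.
\end{proof}

\section{The crossword tile}\label{sec: crossword}

\subsection{Blades and keys}
The lines $x\pm y\in\Z$ cut the plane into \emph{diamonds}. Those centred in $(\Z+\frac12)\times\Z$ are \emph{black} and the others \emph{white}. The points of $\Z^2$ are \emph{knots}. The left and right vertices of a black diamond are knots, as are the top and bottom vertices of a white one. Cut each diamond into four equal squares. The two containing a knot are \emph{blades} and the other two are \emph{caps}; see Figure \ref{fig: chain}. Cut each blade and cap further into $100\times100$ squares, called \emph{pixels}.

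A \emph{key of type $a\in\{0,1,2\}$} is an L-shaped path of pixels in a blade. It starts at the fiftieth pixel along one side and runs perpendicular to that side for three pixels in all. It then turns and continues for $a+3$ more, ending in its \emph{tip}. We shall cut keys out of blades and attach them to whatever lies across that side. The hole is a \emph{socket} and the attached key is a \emph{hook}.

We regard each copy in a tiling as equipped with an isometry carrying the original tile onto it.

\begin{lemma}\label{lem: keys}
Let $Y$ be a tile made of blades, hooks, and convex polygons of diameter at least $20$ pixels. Suppose that each blade has one socket, or two on opposite sides, and that $Y$ does not enter its own sockets. Then in any tiling by $Y$, each socket is exactly filled, tip to tip, by a hook of the same type from another copy.
\end{lemma}

\begin{proof}
Every point of $Y$ outside its hooks is an endpoint of a segment in $Y$ of length $10$ pixels. A segment which starts in the tip of a socket and avoids the interior of the surrounding blade cannot leave the socket, and so is shorter than this. Hence the tip is covered by hooks of other copies, of which only finitely many are nearby.

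At a corner of the closed end of the tip, the blade occupies three right angles. A hook containing this point must fill the fourth, so the tip is one of its pixels. Every pixel of a hook except its tip has two sides across which its tile continues, whereas the tip of the socket has only one free side. So the two tips coincide. The hook must now follow the socket pixel by pixel. The two paths therefore turn at the same place, have the same type, and coincide.
\end{proof}

For $a\in\{0,1\}$, fix a key $S_a$ of type $a$ in the east blade at the origin, opening onto the north blade. To \emph{mark} a knot $p$ with the \emph{letter} $a$ is to transfer each of the four keys $p+R^gS_a$ to the next blade anticlockwise. The east and west blades then have the sockets $p\pm S_a$ and the hooks $p\pm RS_a$. An isometry which carries a hook $p'\pm RS_a$ onto a socket $p\pm S_a$, tip to tip, must be of the form
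\begin{equation}\label{eq: turn}
z\longmapsto p\pm R(z-p').
\end{equation}

\begin{figure}
\centering
\begin{tikzpicture}[scale=1.7]
\begin{scope}
\clip (-0.3,-1.6) rectangle (3.3,1.6);
\foreach \i in {-2,...,5}{
\draw[gray!40] (\i-2,-2)--(\i+2,2);
\draw[gray!40] (\i-2,2)--(\i+2,-2);}
\end{scope}
\foreach \x in {0,2}{
\filldraw[fill=gray!25] (\x,0)--(\x+0.5,0.5)--(\x+1,0)--(\x+0.5,-0.5)--cycle;}
\foreach \x in {0,0.5,1,1.5,2,2.5}{
\filldraw[fill=gray!75] (\x,0)--(\x+0.25,0.25)--(\x+0.5,0)--(\x+0.25,-0.25)--cycle;}
\foreach \s in {1,-1}{
\filldraw[fill=gray!25] (1.5,0)--(1.5+\s*0.083,\s*0.25)--(1.5,\s*0.5)--(1.5+\s*0.25,\s*0.25)--cycle;
\filldraw[fill=gray!25] (1.5,\s*0.5)--(1.417,\s*0.75)--(1.5,\s)--(1.583,\s*0.75)--cycle;
\filldraw[fill=gray!25] (1.5,\s)--(1.5-\s*0.25,\s*1.25)--(1.5,\s*1.5)--(1.5-\s*0.083,\s*1.25)--cycle;}
\foreach \x in {0,1,2,3}{\fill (\x,0) circle (0.03);}
\end{tikzpicture}
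\caption{Three black diamonds of a chain, with keys omitted. Knots are dotted and blades are dark. The outer diamonds have antennae of length $1$, which are their own caps. The middle one has antennae of length $3$.}
\label{fig: chain}
\end{figure}

\subsection{The tile $X$}
Take $m$, $n$ and $E$ from Proposition \ref{prop: stripes} and let $M=2n$. Define a word $U\colon\Z\to\{0,1\}=\Z/2$ by
\[
U(2j)=U(-1-2j)=\one_E(j)+j \pmod 2.
\]
Since $n$ is odd,
\begin{equation}\label{eq: word}
U(-1-i)=U(i),\qquad U(i+M)=U(i)+1.
\end{equation}
Define an even, $M$-periodic function $\ell$ on $\Z$ by $\ell(0)=2m$, $\ell(n)=2m+2$, $\ell(\pm1)=2$, and $\ell=1$ on all other residues.

Let $O_i=(i-\frac12,0)$. The vertical line through $O_i$ runs through a chain of caps, each of height $\frac12$. Divide the horizontal diagonal of each of them into $\ell(i)$ equal parts, and join the points of division to its top and bottom vertices. This cuts the cap into $\ell(i)$ \emph{lenses}, each a union of two triangles. Number the lenses from the right in the upper cap of a diamond, and from the left in a lower cap. The \emph{upper antenna} at $O_i$ consists of the $t$th lens of the $t$th cap above $O_i$, for $t=1,\dots,\ell(i)$. It reaches height $\ell(i)/2$, at a single point. The \emph{lower antenna} is its image under the half-turn about $O_i$.

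Finally, fix a key $O_0+S_2$ of type $2$ in the blade to the right of $O_0$, opening onto the upper cap. The tile $X$ is the union of:
\begin{itemize}
\item the east and west blades at $(i,0)$, marked with the letter $U(i)$, for $0\le i<2M$;
\item the upper antennae at $O_1,\dots,O_{2M}$ and the lower antennae at $O_0,\dots,O_{2M-1}$;
\item the hooks $O_{2M}+S_2$ and $O_0-S_2$, attached to the first lenses of the end antennae,
\end{itemize}
with the sockets $O_0+S_2$ and $O_{2M}-S_2$ removed from the two end blades.

By \eqref{eq: word}, $X$ is invariant under the half-turn about $O_M$. It is also contractible. Indeed, consecutive diamonds meet only in a knot, and consecutive lenses of an antenna meet only in a vertex. Where $\ell(i)=1$, the tile contains the whole diamond, modified by keys. Where $\ell(i)\ge2$, the first lens of each antenna shares a side with one blade of the diamond and meets the other only in $O_i$. So $X$ consists of polygonal discs joined at points in the pattern of a tree.

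\subsection{The unique tiling}
Let
\[
W=\{(x,y)\in\Z^2:x\equiv MU(y)\pmod{2M}\},\qquad W'=\{(y,x):(x,y)\in W\}.
\]
By \eqref{eq: word}, $W'=RW-(1,0)$.

\begin{prop}\label{prop: crossword}
The copies $X+w$ for $w\in W$ and $RX+w'$ for $w'\in W'$ form a tiling. Every tiling by $X$ is isometric to this one, by an isometry after which all copies are placed by a power of $R$ and an integer translation.
\end{prop}

\begin{proof}
Take a tiling, and move it so that $X$ itself is one of the copies. By Lemma \ref{lem: keys} and the symmetry of $X$, the sockets of type $2$ are filled by $X\pm(2M,0)$. So the whole row $X+2M\Z\times\{0\}$ is present. By Lemma \ref{lem: keys} and \eqref{eq: turn}, an integer translate of $RX$ passes through each knot of this row, and has the same letter there. These translates extend to whole columns, which in turn force whole rows at every height. Thus there are functions $f,g\colon\Z\to\Z/2M$ such that the tiling contains $X+(x,y)$ whenever $x\equiv f(y)$, and $RX+(x,y)$ whenever $y\equiv g(x)$. Moreover
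\begin{equation}\label{eq: cross}
U(x-f(y))=U(y-g(x))\qquad\text{for all }(x,y)\in\Z^2.
\end{equation}

An antenna of length at least $2$ enters a cap of the next row, so the antennae of that row in the same place cannot have length $1$. Hence the set $\{0,\pm1,n\}+f(y)$ is contained in $\{0,\pm1,n\}+f(y+1)$ modulo $M$. This forces $f(y)\equiv f(y+1)\pmod M$, and the same argument applies to $g$.

After a translation we may therefore write $f=M\varphi$ and $g=M\psi$ with $\varphi,\psi\colon\Z\to\Z/2$. By \eqref{eq: word}, equation \eqref{eq: cross} becomes
\[
U(x)+\varphi(y)=U(y)+\psi(x).
\]
So $\varphi=\psi=U+\epsilon$ for a constant $\epsilon$. Translating by $(M,0)$ changes $\epsilon$, so we may take $\epsilon=0$. The tiling then contains all the copies in the statement.

It remains to see that these copies do form a tiling, which also leaves no room for others. Ignore the keys at first. The rows cover each black blade once. All rows have the same antenna length $\ell$ on a given vertical line, as their offsets are multiples of $M$. In an upper cap on that line, the odd-numbered lenses are supplied by the upper antennae of the rows beneath it, and the even-numbered lenses by the lower antennae of the rows above it, each exactly once. Lower caps are covered symmetrically, and the columns cover the white diamonds in the same way. Finally, the keys of type $2$ are exchanged between consecutive copies, and all four blades at the knot $(x,y)$ are marked with the letter $U(x)+U(y)$. So all the keys fit.
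\end{proof}

\section{Aperiodicity and undecidability}\label{sec: main}

Put $w_1=(2M,2m)$ and $w_2=(-M,2m+2)$, and define
\[
T=X\cup(X+w_1)\cup(X+w_2).
\]

\begin{lemma}
The three copies of $X$ have disjoint interiors, and $T$ is contractible.
\end{lemma}

\begin{proof}
The tile $X$ lies in the strip $-1\le x\le2M$. So $X+w_1$ and $X+w_2$ are disjoint, and $X$ can meet $X+w_1$ only where $2M-1\le x\le 2M$. There $X$ lies below height $m$ and $X+w_1$ lies above it, apart from the common end $(2M-\frac12,m)$ of two antennae.

Similarly, $X$ lies below height $m+1$, which it attains only above $O_n$ and $O_{3n}$. The copy $X+w_2$ lies above this height, which it attains only above $O_{-n}$ and $O_n$. So they too meet in exactly one point. Since $X$ is contractible, so is $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Define an injective homomorphism $\iota\colon\Z^2\to M\Z\times\Z$ by
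\[
\iota(x,y)=xw_1+yw_2=\bigl(M(2x-y),\,2\lambda(x,y)\bigr),
\]
so that $T=X+\iota(\delta)$. As $X$ is centrally symmetric, $-T$ is a translate of $X-\iota(\delta)$.

A tiling by $T$ splits into a tiling by $X$, which we normalise by Proposition \ref{prop: crossword}. The copies of $T$ are then placed as in (3), and those made of horizontal copies of $X$ partition $W$ into translates of $\pm\iota(\delta)$. Conversely, such a partition of $W$ rotates to a partition of $W'$, and the two together give a tiling by $T$.

Each translate of $\pm\iota(\delta)$ lies in one of the finitely many cosets of $\iota(\Z^2)$ in $M\Z\times\Z$. As $\lambda$ is surjective, each coset may be parametrised by $z=(x,y)\in\Z^2$ as
\[
(Mk,0)+\iota(z)\qquad\text{or}\qquad(Mk,-1)-\iota(z).
\]
In both cases the point lies in $W$ if and only if $k+y\equiv U(2\lambda(z))\pmod 2$. Since $m$ is even we have $\lambda(z)\equiv y$, and the condition becomes $\one_E(\lambda(z))\equiv k$. So each coset meets $W$ in a copy of $C$ or of $\Z^2\setminus C$, and both occur. Parts (1) and (3) now follow from Proposition \ref{prop: stripes}.

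If a tiling by $T$ has a non-zero period, we may split its tiles compatibly with that period. The period then preserves $W$, so a non-zero multiple of it lies in $\iota(\Lambda)$. The resulting tromino tiling of $C$ is periodic, and so is the tiling by $\tau$. Conversely, a set of Wang tiles with a periodic tiling has a doubly periodic one \cite[Section 11.1]{GrS}. Using it on every copy of $C$, together with Proposition \ref{prop: stripes}(1), gives a doubly periodic tiling by $T$. This proves (2).
\end{proof}

\section{Tiles of bounded size}\label{sec: bounded}

To prove Theorem \ref{thm: bounded} we fix the Wang tiles once and for all. The input, a prime $N$, will be encoded in the distance between certain pieces of the tile.

\subsection{Tiling equations}
In this section we move the origin to a vertex of the diamonds which is not a knot. The black diamonds are then centred at the points of $\mathbb B=\Z\times(\Z+\frac12)$, and $R$ still exchanges the two colours. We write $A\oplus B$ for a sumset in which each element is represented exactly once.

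\begin{lemma}\label{lem: equations}
Let $\Gamma=-\Gamma$ be a finite non-empty subset of $\mathbb B$, and let $A_j,B_j\subset\Z^2$ be finite. Consider the equations
\begin{equation}\label{eq: layers}
(W_0\oplus A_j)\sqcup(W_1\oplus B_j)=\Z^2,\qquad j=1,2,3,4.
\end{equation}
There is a union $Y=-Y$ of at most $40000\bigl(|\Gamma|+\sum_j(|A_j|+|B_j|)\bigr)$ pixels such that:
\begin{enumerate}
\item after an isometry, any tiling by $Y$ consists of copies $Y+w$ for $w\in W_0$ and $RY+w$ for $w\in W_1$, all placed by powers of $R$ and integer translations, where both $(W_0,W_1)$ and $(R^{-1}W_1,R^{-1}W_0)$ solve \eqref{eq: layers};
\item if $W_0=-W_0$, $W_1=RW_0$ and $W_0\oplus\Gamma=\mathbb B$, and \eqref{eq: layers} holds, then these copies form a tiling.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix four parallel strips $c_1,\dots,c_4$ of $1\times100$ pixels in one cap of a black diamond. The strips $R^gc_j+z$, for $0\le g<4$ and $z\in\Z^2$, have disjoint interiors. Mark every knot with the letter $0$, and call a diamond with these strips removed a \emph{frame}. Let $Y$ consist of the frames centred at $\Gamma$ and the strips $\pm(c_j+A_j)$ and $\pm R(c_j+B_j)$.

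Suppose that $Y$ belongs to a tiling. By Lemma \ref{lem: keys} and \eqref{eq: turn}, all four frames at any knot of $Y$ belong to integer translates of $Y$ or $RY$, and the same then holds at their knots. Since a frame contains two knots, such translates supply every frame in the plane. The strips which remain are too thin to hold a blade, so there are no other copies.

The $j$th equation says that each strip of $c_j+\Z^2$ is covered once. Applying this also to the rotated tiling gives (1). In (2), the black frames and the strips $c_j+\Z^2$ are each covered once. The configuration is invariant under $R$, so the same is true of all other frames and strips.
\end{proof}

\subsection{A fixed set of Wang tiles}
We use the following theorem of Durand, Romashchenko and Shen \cite[Theorem 10]{DRS} and of Aubrun and Sablik \cite{AS}. If a subshift $\Sigma\subset\{0,1\}^\Z$ is defined by a computably enumerable list of forbidden words, then there is a finite set of Wang tiles, each carrying a symbol $0$ or $1$, whose tilings display exactly the arrays $(i,j)\mapsto\xi(i)$ with $\xi\in\Sigma$.

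Fix a computably enumerable, non-computable set $K$ of odd primes. Let $\Sigma$ consist of the sequences in which every finite maximal run has length an odd prime outside $K$, and any two consecutive finite maximal runs have equal length. For an odd prime $N$,
\begin{equation}\label{eq: anti}
N\notin K\iff\text{some }\xi\in\Sigma\text{ satisfies }\xi(i+N)=1-\xi(i)\text{ for all }i.
\end{equation}
Indeed, all runs of such a $\xi$ have the same prime length, and this divides $N$.

Take Wang tiles for $\Sigma$, and replace each tile $t$, with symbol $\eta$, by the block
\[
\begin{array}{|c|c|}\hline p_\eta&(t,1)\\ \hline q&(t,2)\\ \hline (t,4)&(t,3)\\ \hline\end{array}
\]
of new tiles, where $p_0$, $p_1$ and $q$ do not depend on $t$. Allow the adjacencies that occur within a block, or between the blocks of two tiles which were allowed to be adjacent. Call the new set $\tau$. Its tilings split into blocks and correspond to the old ones. So each has a parity $b\in\{0,1\}$ and a sequence $\xi\in\Sigma$ such that $p_\eta$ lies above $q$ somewhere in column $2i+b$ if and only if $\eta=\xi(i)$. All such pairs $(b,\xi)$ occur.

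Apply Section \ref{sec: tromino} to $\tau$. For $\eta,b\in\{0,1\}$ and $i,j\in\Z$, consider the track of $h_b(p_\eta)-h_b(q)$ on the edge $((3i+b,j),1)$. The node at which its gate starts is a \emph{special node of kind $(\eta,b,i)$}, and the levels of the cells over it are \emph{special levels}. These lie in $E$. The cells of a given level form a single orbit under $3\beta$, so every cell of special level lies over a special node. Increasing $i$ by $1$ increases the levels by $n$.

\subsection{Colouring the rows}
Fix an odd prime $r$ not dividing $n$, and put $P=4rn$ and $\kappa=P+1$. None of the data so far depends on the input, which is an odd prime $N\ne r$. Let $\gamma=4nN$.

Each integer $s\equiv1\pmod4$ is uniquely of the form $1+4(rj+n\epsilon)$ with $0\le\epsilon<r$. We call $j$ its \emph{level} and $\epsilon$ its \emph{sheet}. Adding $\gamma$ to $s$ preserves $j$ modulo $n$ and adds $N$ to $\epsilon$ modulo $r$. Adding $r\gamma$ preserves $\epsilon$ and adds $nN$ to $j$.

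If $j$ is not special, let $\varphi_0(s)=\one_E(j)$ for $\epsilon=0$ and $\varphi_0(s)=\epsilon+2$ for $\epsilon\neq0$. For odd $s$ define a two-element subset of $\Z/\kappa$ by
\[
\Pi(s)=\begin{cases}
\{\varphi_0(s),\varphi_0(s+\gamma)\}&\text{if }s\equiv1\pmod 4\text{ has non-special level},\\
\{1,2\}&\text{if }s\equiv1\pmod 4\text{ has special level},\\
-\Pi(-s-\gamma)&\text{if }s\equiv3\pmod4.
\end{cases}
\]
Then $\Pi$ has period $P$. A colouring $\varphi$ of the odd integers by $\Z/\kappa$ is \emph{admissible} if $\{\varphi(s),\varphi(s+\gamma)\}=\Pi(s)$ for all odd $s$.

For $s\equiv1\pmod4$ this condition is easily solved. On non-special levels it says that $\varphi=\varphi_0$, because $\varphi_0(s-\gamma)$, $\varphi_0(s)$ and $\varphi_0(s+\gamma)$ are distinct. On special levels it says that $\varphi$ alternates between $1$ and $2$ in steps of $\gamma$. Since $r$ is odd, such an alternation is determined by its values on sheet $0$, which are subject only to the rule
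\begin{equation}\label{eq: rule}
\text{the special levels $j$ and $j+nN$ receive different colours from }\{1,2\}.
\end{equation}
Any solution extends to an admissible colouring by setting $\varphi(-s)=-\varphi(s)$. We call these colourings \emph{symmetric}; they exist for every $N$.

For any colouring $\varphi$, put
\[
W_\varphi=\{(x,\kappa s):s\text{ odd},\ x\in P\Z,\ x\equiv\varphi(s)\ (\mathrm{mod}\ \kappa)\},
\]
and define the injective homomorphism $\jmath(x,y)=(\kappa Px,\,4r\kappa\lambda(x,y))$.

\begin{lemma}\label{lem: colourings}
If $\varphi$ is admissible and $W_\varphi$ can be partitioned into translates of $\pm\jmath(\delta)$, then $N\notin K$. If $N\notin K$, then there is a symmetric admissible colouring with this property.
\end{lemma}

\begin{proof}
Each sheet colours the levels, and hence the cells. Splitting $W_\varphi$ into cosets of $\jmath(\Z^2)$, we see that its rows with $s\equiv1\pmod4$ can be partitioned if and only if every colour class of cells, in every sheet, has a tromino tiling.

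Suppose that they do. In sheet $0$ the classes $1$ and $2$ together make up $C$, so we obtain a tromino tiling of $C$. It gives a tiling by $\tau$ and hence a pair $(b,\xi)$. For each $i$, some gate starting at a special node of kind $(\xi(i),b,i)$ is used. Its third cell has non-special level and so has colour $1$. Its two cells over the special node therefore have colour $1$ as well. By \eqref{eq: rule}, the corresponding cells over nodes of kind $(\xi(i),b,i+N)$ have colour $2$, and the gates there cannot be used. Hence $\xi(i+N)\ne\xi(i)$, and $N\notin K$ by \eqref{eq: anti}.

Conversely, take $\xi$ as in \eqref{eq: anti} and a tiling by $\tau$ with pair $(0,\xi)$. In sheet $0$, give the three levels of the nodes of kind $(\eta,b,i)$ colour $1$ if $\eta=\xi(i)$, and colour $2$ otherwise. This satisfies \eqref{eq: rule}, and so defines a symmetric admissible colouring. In the tromino tiling of Lemma \ref{lem: wires}, the nodes of colour $2$ carry resting trominoes, so classes $1$ and $2$ of sheet $0$ are tiled. Class $0$ is $\Z^2\setminus C$. In every other sheet the three cells over each node have the same colour, so resting trominoes suffice. The rows with $s\equiv3\pmod4$ are dealt with by the symmetry $W_\varphi=-W_\varphi$.
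\end{proof}

\subsection{The tile}
In what follows, intervals are intervals of integers. Let
\[
F=P[0,\kappa)\times\{0\},\qquad G=\kappa[0,P)\times P[0,\kappa),\qquad D_1=[0,P)\times[0,2\kappa).
\]
Obtain $D_2$ and $D_3$ from $D_1$ by moving the point $(0,0)$ to $(P,0)$ and to $(0,2\kappa)$, respectively. The set
\[
Z=\{(x,y)\in\Z^2:y\text{ odd},\ x\bmod\kappa\in\Pi(y)\}
\]
is invariant under $\kappa\Z\times P\Z$. We apply Lemma \ref{lem: equations} with
\begin{gather*}
\Gamma=\pm\bigl([0,\kappa P)\times([0,\kappa)+\tfrac12)\bigr),\qquad A_j=F+D_j,\quad B_j=\emptyset\quad(j=1,2,3),\\
A_4=G\cup\bigl(G-(0,\kappa\gamma)\bigr),\qquad B_4=RF+\bigl(([0,2\kappa)\times[0,P))\setminus Z\bigr),
\end{gather*}
where $\pm$ denotes the union of a set and its negative. The resulting tile $Y$ is computable from $N$, and its number of pixels is bounded independently of $N$.

We make two observations about an arbitrary colouring $\varphi$. First, as $P$ and $\kappa$ are coprime,
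\[
W_\varphi\oplus F=P\Z\times(\kappa+2\kappa\Z),
\]
and every solution of this equation is of the form $W_\varphi$. Second, each odd $y$ is uniquely $\kappa s+Pt$ with $s$ odd and $0\le t<\kappa$, and then $y\equiv s\pmod P$. In row $y$ the sum $W_\varphi+A_4$ covers the classes $\varphi(s)$ and $\varphi(s+\gamma)$ modulo $\kappa$, once each. So
\begin{equation}\label{eq: read}
W_\varphi\oplus A_4=Z\iff\varphi\text{ is admissible}.
\end{equation}

\begin{lemma}\label{lem: Y}
In any tiling by $Y$, normalised as in Lemma \ref{lem: equations}, the set $W_0$ is a translate of $W_\varphi$ for an admissible $\varphi$. Every symmetric admissible $\varphi$ gives a tiling with $W_0=W_\varphi$ and $W_1=RW_\varphi$.
\end{lemma}

\begin{proof}
Let $v=\one_{W_0}*\one_F$. The first three equations say that $v*\one_{D_j}=1$. Subtracting them shows that $v$ has the periods $(P,0)$ and $(0,2\kappa)$. The first equation then shows that $v$ is the indicator of a coset of $P\Z\times2\kappa\Z$. Likewise, $W_1\oplus RF$ is a coset of $2\kappa\Z\times P\Z$.

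Thus $W_1\oplus B_4$ is a translate of $\Z^2\setminus Z$, and after a translation the fourth equation gives $W_0\oplus A_4=Z$. In particular, $W_0$ lies in odd rows. Since $\gcd(\kappa,P)=1$ and $\gcd(2\kappa,P)=2$, a further translation by $\kappa\Z\times P\Z$ makes $W_0\oplus F=P\Z\times(\kappa+2\kappa\Z)$. So $W_0=W_\varphi$, and $\varphi$ is admissible by \eqref{eq: read}.

Conversely, let $\varphi$ be symmetric and admissible. Then $W_\varphi=-W_\varphi$ and $W_\varphi\oplus\Gamma=\mathbb B$. The first three equations hold by the first observation. The fourth holds by \eqref{eq: read}, because $RW_\varphi\oplus RF=(\kappa+2\kappa\Z)\times P\Z$ preserves $Z$. Now apply Lemma \ref{lem: equations}(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: bounded}]
Let $T_N=Y+\jmath(\delta)$. For a symmetric admissible $\varphi$, the set $W_\varphi$ contains a translate of $\jmath(\delta)$, given by any non-special node in sheet $1$. By Lemma \ref{lem: Y}, the three copies of $Y$ in $T_N$ therefore have disjoint interiors.

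As in Section \ref{sec: main}, a tiling by $T_N$ splits into a tiling by $Y$ and partitions $W_0$ into translates of $\pm\jmath(\delta)$. Conversely, such a partition of $W_\varphi$, with $\varphi$ symmetric and admissible, gives together with its rotation a tiling by $T_N$ without reflections. By Lemmas \ref{lem: colourings} and \ref{lem: Y}, $T_N$ admits a tiling if and only if $N\notin K$. It is a union of a bounded number of pixels, and a similarity carries the pixels to the squares of the unit grid.
\end{proof}

\begin{remark}
The tilings just constructed preserve the grid. So tiling $\Z^2$ by one set of at most $c$ points is undecidable when quarter-turns are allowed, although it is decidable for translations alone \cite{Bha}. We do not know whether half-turns suffice.
\end{remark}

\begin{remark}
We have not proved undecidability for a topological disc. Theorem \ref{thm: main} gives a tree of discs, and Theorem \ref{thm: bounded} a bounded but very large number of them. Cut points are essential to the first construction, since the rows of the crossword must pass through its columns. They let every tile share boundary arcs with a large number of others, whereas Euler's formula limits the average to six in a normal tiling by discs. A different mechanism therefore seems to be needed for that case.
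\end{remark}

\end{document}
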